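\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\osp}{\mathfrak{osp}}\newcommand{\git}{/\!\!/}
\newcommand{\tR}{\widetilde R}\newcommand{\tF}{\widetilde F}
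\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sat}{Sat}\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}

\title{Relative Langlands Duality for All Orthosymplectic Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove the local relative Langlands duality for $\SO_N\times\Sp_{2n}$ acting on $\CC_+^N\otimes\CC_-^{2n}$, for all $N,n\geq1$. The category of spherical modules over the loop Weyl algebra is equivalent, as a module over the derived Satake category, to the category of equivariant perfect complexes on an equivariant Slodowy slice of hook type. For odd $N$ the dual group is the metaplectic one. This extends the theorems of Mezer ($N=2n$) and of Braverman, Finkelberg, Kazhdan and Travkin ($N=2n+1$). The same proof covers the exceptional Lie superalgebras $\mathfrak f(4)$ and $\mathfrak g(3)$. As a consequence, we compute the derived spherical theta correspondence for every orthosymplectic pair.
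\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{The topic of this paper}
Theorem \ref{thm:main} below identifies a geometric category, attached to the odd part of a Lie superalgebra, with a spectral category, attached to a Slodowy slice. Mezer \cite{Mez} proved it for $\osp(2n|2n)$. We prove it with no restriction on rank or parity.

Let $V$ be a symplectic space of dimension $2n\geq2$, let $V'$ be a non-degenerate quadratic space of dimension $N\geq1$, and let $H=\SO(V')$. We also allow two \emph{exceptional cases}: $H=\mathrm{Spin}_7$ with $(N,n)=(8,1)$, and $H=\mathrm G_2$ with $(N,n)=(7,1)$. Put
$$G=H\times\Sp(V),\qquad M=V'\otimes V .$$
The dual group $\check G$ is $\check H\times\SO_{2n+1}$ for even $N$. For odd $N$ it is the metaplectic dual $\check H\times\Sp_{2n}$.

We describe the spectral category first. Write $\check G=\check G_1\times Q$ as in the following table.
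\begin{center}
\begin{tabular}{l|c|c|c|c}
&$\check G_1$&$Q$&type of $e$&$a$\\\hline
$\osp(2m|2n)$, $m\leq n$&$\SO_{2n+1}$&$\SO_{2m}$&$(a,1,\dots,1)$&$2n-2m+1$\\
$\osp(2m|2n)$, $m>n$&$\SO_{2m}$&$\SO_{2n+1}$&$(a,1,\dots,1)$&$2m-2n-1$\\
$\osp(2m+1|2n)$&$\Sp_{2\max(m,n)}$&$\Sp_{2\min(m,n)}$&$(a,1,\dots,1)$&$2|m-n|$\\
$\mathfrak f(4)$&$\mathrm{PSp}_6$&$\SO_3$&$(3,3)$&\\
$\mathfrak g(3)$&$\mathrm G_2$&$\Sp_2$&short root&
\end{tabular}
\end{center}
In each row $Q$ is $\SO(U)$ or $\Sp(U)$ for its standard representation $U$. It is also a subgroup of $\check G_1$, centralizing an $\mathfrak{sl}_2$-triple $(e,h,f)$ of the indicated type. Set
$$S=e+\ker(\operatorname{ad}f)\subset\cg_1\cong\cg_1^*,\qquad\check M=\check G_1\times S\subset T^*\check G_1 .$$
This is a symplectic variety \cite[\S2.1]{FU}. The action of $\check G$, its moment map, and the grading action of $\GG_m$ are
$$(g_1,q)(g,s)=(g_1gq^{-1},\Ad_qs),\quad\mu(g,s)=(\Ad_gs,-s|_\fq),\quad c\cdot(g,s)=(gc^h,c^2\Ad_{c^{-h}}s).$$
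When $a=0$ we take $e=0$ and replace $S$ by $\fq^*\times U$, with $U$ of weight $1$. Thus $\check M=T^*\Sp_{2n}\times U$ in that case, and the moment map of $U$ is added to the second component of $\mu$.

The spectral category $D^{[]}_{\mathrm{perf},\check G}(\check M)$ consists of the $\check G$-equivariant perfect modules over the graded ring $\CC[\check M]$, viewed as a dg-algebra with zero differential. As in \cite{BFKT}, this ring is commutative in the ordinary sense even when it has elements of odd degree.

We turn to the geometric category. Let $\cO=\CC[[t]]\subset\cK=\CC((t))$ and let $\cW$ be the completed Weyl algebra of $M_\cK$. Let
$$\cC=\cW\text{-mod}^{G_\cO,\mathrm{lc}}$$
be the category of locally compact strongly equivariant $\cW$-modules, and let $E_0=\cW/\cW M_\cO\in\cC$. The Weil representation gives an action on $\cC$ of the category $\Sat^c$ of locally compact $G_\cO$-equivariant D-modules on $\Gr_G$. For odd $N$ these D-modules are twisted along $\Gr_{\Sp(V)}$ by the power $-1/2$ of the determinant bundle. Derived Satake identifies $\Sat^c$ with $D^{[]}_{\mathrm{perf},\check G}(\cg^*)$, where linear functions on $\cg^*$ have degree $2$.

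\begin{theorem}\label{thm:main}
For all $N,n\geq1$, and in the two exceptional cases, there is an equivalence
$$\cC\cong D^{[]}_{\mathrm{perf},\check G}(\check M)$$
of module categories over $\Sat^c\cong D^{[]}_{\mathrm{perf},\check G}(\cg^*)$. It sends $E_0$ to the structure sheaf.
\end{theorem}

\begin{remark}
Since $\check M/\check G=S/Q$, the spectral category is also $D^{[]}_{\mathrm{perf},Q}(S)$. The equivalence is one of module dg-categories. For this we take the dg-enhancement of derived Satake given by weights (Section \ref{sec:formality}). A sign in the metaplectic Satake equivalence is fixed in Section \ref{sec:satake}.
\end{remark}

\subsection{Relative Langlands duality}
Theorem \ref{thm:main} is an instance of the local conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite[Conjecture 7.5.1]{BZSV}, in its non-polarized and possibly anomalous form. Following \cite{BDFRT}, the S-dual of $M$ is the spectrum of the cohomology of the inner endomorphism algebra of $E_0$. So we obtain:

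\begin{theorem}\label{thm:dual}
The S-dual of $G\circlearrowright M$ is $\check G\circlearrowright\check M$, as a graded $\check G$-variety over $\cg^*$.
\end{theorem}

These pairs are rows 3--9 of the table of Finkelberg and Ukraintsev \cite[Table 1]{FU}. The equivalence was known for $N=2n+1$ \cite{BFKT} and for $N=2n$ \cite{Mez}, and for $N=1$ it is essentially contained in \cite{BDFRT}. The general even case is announced in \cite{Mez} as future work. Rows 1 and 2 of the table concern $\mathfrak{gl}(m|n)$, for which see Fu \cite{Fu} and the work of Chen and Wang cited in \cite{BFKT}. Together with these, Theorem \ref{thm:main} covers all basic classical Lie superalgebras, since $D(2,1;\alpha)$ gives the same representation as $\osp(4|2)$.

We do not treat the converse duality, in which $\check M$ is on the geometric side; see \cite{BFT1,BFT2} for cases of it. Nor do we treat factorization or loop rotation.

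\subsection{Theta correspondence as Langlands functoriality}
Let $G_1,G_2$ be the factors of $G$ dual to $\check G_1,Q$. Let $\mathrm{act}_i:\Sat_{G_i}\to\Ind(\cC)$ be the action on $E_0$ of the ind-completed Satake category of $G_i$, and let $a_i$ be its right adjoint. The theta lifts are $a_2\circ\mathrm{act}_1$ and $a_1\circ\mathrm{act}_2$. The two components of the moment map give a correspondence
$$\cg_1^*/\check G_1\xleftarrow{\ \mu_1\ }S/Q\xrightarrow{\ \mu_2\ }\fq^*/Q .$$

\begin{theorem}
Under derived Satake, $a_j\circ\mathrm{act}_i\cong\mu_{j*}\mu_i^*$. Moreover, let $\rho\in\Rep(\check G_1)$, and let $\rho_k\in\Rep(Q)$ be the $k$-eigenspace of $h$ in $\rho$. Then $\IC_\rho*E_0\cong\bigoplus_k\IC_{\rho_k}*E_0[k]$.
\end{theorem}
\begin{proof}
Theorem \ref{thm:main} identifies $\mathrm{act}_i$ with $\mu_i^*$, and hence $a_j$ with $\mu_{j*}$. The pullback of $\rho$ to $S/Q$ is $\rho|_Q$, graded by $h$. The sign of this grading is immaterial because $\rho_k\cong\rho_{-k}$.
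\end{proof}
For $N=2n$ this is proved in \cite{Mez}. For even $N$ the $\ell$-adic version of the second statement is due to Lysenko \cite{Lys}.

\subsection{Outline of the proof}
As in \cite{BFKT,Mez}, we show that $E_0$ generates $\cC$ and then compute a deequivariantized endomorphism algebra $A$. Those papers first match the two Hecke actions and then construct a pseudo-slice. We need neither step.

Instead, we compare $A$ with the algebra $A_0$ of the smallest representation having the same anomaly as $M$. Both are free over the equivariant cohomology of a point. By localization, they differ in codimension one only along the weight hyperplanes of $M$, and there in an explicit way. Luna's slice theorem shows that $\CC[\check M]$ has the same local structure. A rigidity statement for torsors under the regular centralizer then gives $A\cong\CC[\check M]$. Finally, we deduce formality from a Galois symmetry of the universal ring object of \cite{BDFRT}.

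Reduction to codimension one goes back to \cite{BFM,BFN1}. For representations of cotangent type it underlies the gluing descriptions of Teleman \cite{Te}, Gannon and Webster \cite{GW}, and Ginzburg \cite{Gi}, which Dias \cite{Di} used to compute the S-dual for $\mathfrak{gl}(m|n)$. Those descriptions use an invariant polarization, which $M$ usually lacks. We use polarizations only over Levi subgroups of semisimple rank at most one.

\subsection{Structure of this paper}
Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:generation} proves generation, and Section \ref{sec:deeq} introduces $A$. Section \ref{sec:rigidity} contains the rigidity statement. Its hypotheses are checked for $\CC[\check M]$ in Section \ref{sec:invariants} and for $A$ in Section \ref{sec:localization}. Section \ref{sec:formality} proves formality, and Section \ref{sec:end} concludes.

\section{Notation and preliminaries}\label{sec:prelim}
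Categories are dg-categories and $\Hom$ is derived. We put $\Sat=\Ind(\Sat^c)$. A \emph{ring object} is an associative algebra for convolution.

\subsection{Weights}
Fix a maximal torus $T\subset G$ with Weyl group $W$. Put
$$\Lambda=X_*(T)=X^*(\check T),\quad\ft=\check\ft^*,\quad R=\CC[\ft],\quad F=\operatorname{Frac}R,\quad\Sigma=\ft/W=\cg^*\git\check G .$$
Thus $R^W=H_G^\bullet(\mathrm{pt})$. The groups $G$ and $\check G$ have the same root hyperplanes in $\ft$. In all our cases $\pi_1(G)$ is cyclic.

Let $M_0=0$ for even $N$, and let $M_0=V$, with trivial action of $H$, for odd $N$. Denote the weights of $V$ by $\pm y_j$. The weights of $M$ are those of $M_0$ together with the weights $\beta\pm y_j$, where $\beta$ is a non-zero weight of $V'$. We call the latter \emph{matter weights}. They are primitive, have multiplicity one, and are permuted transitively by $W$ up to sign. A matter weight $\chi$ is not proportional to a root, nor to a weight of $M$ other than $\pm\chi$.

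For a symplectic representation $P$ and $\lambda\in\Lambda$, let $d_P(\lambda)=\sum_\chi\max(0,\chi(\lambda))$, the sum being over the weights of $P$. The weights of $V'$ add up to zero, so
\begin{equation}\label{eq:parity}
d_M(\lambda)\equiv N\sum\nolimits_jy_j(\lambda)\equiv d_{M_0}(\lambda)\pmod 2 .
\end{equation}
The determinant bundle $\cD_M$ on $\Gr_G$ is $\cD_{V'}^{2n}\boxtimes\cD_V^N$. It differs from $\cD_{M_0}$ by the square of a multiplicative line bundle. We use this to identify the twistings $\cD_M^{-1/2}$ and $\cD_{M_0}^{-1/2}$.

\subsection{Modules over the Weyl algebra}\label{sec:weyl}
We use the Heisenberg model of \cite[Lemma 2.2.1]{BFT2} and \cite[\S\S3.2, 5.1]{Mez}. In it, objects of $\cC$ are coherent $G_\cO$-equivariant twisted D-modules on $M_\cK/M_\cO$.

Let $y\in M_\cK/M_\cO$ have a lift $m$. The stabilizer of $y$ acts on the twisting at $y$ by an additive character, with differential proportional to $\xi\mapsto\operatorname{Res}\langle m,\xi m\rangle$. The point $y$ is \emph{relevant} if this differential vanishes. Equivariant objects have zero $!$-fibre at all other points. On a relevant orbit with connected stabilizers there is a unique equivariant twisted connection of rank one. It generates the locally compact equivariant category of the orbit.

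For $g\in G_\cK$, the module $gE_0$ is a twisted connection of rank one on the vector space $(gM_\cO+M_\cO)/M_\cO$. The Hecke action on $E_0$ is computed by integrating this family over $\Gr_G$.

\subsection{Ring objects}
Let $P$ be a symplectic representation of a connected reductive group $L$. Let $\cA_{L,P}$ be the inner endomorphism algebra of the corresponding module $E_0$, so that
$$\Hom(\cF,\cA_{L,P})=\Hom(\cF*E_0,E_0).$$
It is a $\cD_P^{-1/2}$-twisted ring object on $\Gr_L$ \cite{BDFRT}. We use the following properties.
\begin{itemize}
\item[(R1)] The costalk of $\cA_{L,P}$ at $t^\lambda$ is $\CC[-d_P(\lambda)]$. We have $\cA_{L,0}=\omega_{\Gr_L}$ and $\cA_{L,P\oplus P'}=\cA_{L,P}\otimes^!\cA_{L,P'}$.
\item[(R2)] Let $L'\to L$ have finite kernel and induce $\iota:\Gr_{L'}\to\Gr_L$. Then $\cA_{L',P}=\iota^!\cA_{L,P}$ as algebras, for the usual lax monoidal structure on $\iota^!$. Indeed, $\cA_{L,P}$ is the monad of the equivariant functor $\text{D-mod}(\Gr_L)\to\cW\text{-mod}$ defined by $E_0$, and the functor for $L'$ is obtained by composing with $\iota_*$.
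\item[(R3)] If $P=T^*Y$ for a representation $Y$ of $L$, there is a homomorphism of ring objects $z:\cA_{L,P}\to\cE_Y$. Here $\cE_Y$ is \emph{invertible}: it is locally a shift of the dualizing sheaf, and its multiplication is an isomorphism on the convolution Grassmannian. The shift at $t^\lambda$ has the parity of $d_P(\lambda)$. On $T$-equivariant costalks at $t^\lambda$, the map $z$ is multiplication by $\prod_\chi\chi^{\max(0,-\chi(\lambda))}$, the product being over the weights of $Y$.
\end{itemize}
In the Schr\"odinger model $\text{D-mod}(Y_\cK)$, the map $z$ is restriction to the origin. The product in (R3) is, up to sign, the Euler class of $t^\lambda Y_\cO/(t^\lambda Y_\cO\cap Y_\cO)$. Under the comparison of \cite{BDFRT} with \cite{BFN2}, $z$ is the map $\mathbf z^*$ of \cite[\S5]{BFN1}.

We write $\cA=\cA_{G,M}$ and $\cA_0=\cA_{G,M_0}$. We call $\cA_{\Sp(P),P}$ the \emph{universal} ring object.

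\subsection{Derived Satake}\label{sec:satake}
Let $\dim P=2d$. By \cite{DLYZ}, there is a monoidal equivalence $\varepsilon$ from the twisted Satake category of $\Sp(P)$ to the untwisted Satake category of $\SO_{2d+1}$. It is linear over the equivariant cohomology of a point and sends $\IC_\lambda$ to $\IC_\lambda$. It sends the universal ring object to the dualizing sheaf $\omega$; see \cite[\S3]{BDFRT} and \cite[\S2.1.4]{BFT2}. We need the following complement.

\begin{lemma}\label{lem:omega}
The isomorphism $\varepsilon(\cA_{\Sp(P),P})\cong\omega$ can be chosen to be an isomorphism of algebras. Every monoidal autoequivalence $\tau$ that fixes the isomorphism class of each $\IC_\lambda$ fixes the isomorphism class of this algebra.
\end{lemma}
\begin{proof}
Write $\omega=\omega_+\oplus\omega_-$ according to the two components of $\Gr_{\SO_{2d+1}}$. The complex $\Hom(\omega^{*k},\omega)$ is the equivariant cohomology of the $k$-fold convolution Grassmannian. It vanishes in negative degrees, and in degree zero it is the space of functions on $(\ZZ/2)^k$. So an algebra structure on $\omega$, with all its coherences, is determined by four structure constants. The unit axiom fixes three of them. After rescaling $\omega_-$, there is only one structure for which $\omega_-*\omega_-\to\omega_+$ is non-zero. The universal ring object has this property: by (R2) and (R3) for the maximal torus, the product of its equivariant costalks at $t^\lambda$ and $t^{-\lambda}$ is non-zero.

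It remains to prove that $\tau\omega_\pm\cong\omega_\pm$ as objects. The functor $\tau$ preserves the subcategory of objects supported on any closed union of orbits. It therefore preserves standard and costandard objects, and hence the Verdier dual of the ordinary t-structure on constructible sheaves. A Schubert variety $Z$ is normal, so $\CC_Z=R^0j_*\CC$ for the embedding $j$ of its open orbit. Dually, $\omega_Z$ is a truncation of a standard object. Hence $\tau\omega_Z\cong\omega_Z$. Each of $\omega_\pm$ is the colimit of a sequence of such objects along non-zero maps, and $\Ext^0(\omega_Z,\omega_{Z'})=\CC$ for $Z\subset Z'$. The claim follows.
\end{proof}

Put $G'=G$ for even $N$ and $G'=H\times\SO_{2n+1}$ for odd $N$. Then $\Sat$ is monoidally equivalent to the untwisted Satake category of $G'$, and $\cA_0$ corresponds to the algebra $\omega_{\Gr_{G'}}$. Composing with \cite{BF} gives $\Phi:\Sat\cong\mathrm{QCoh}^{[]}_{\check G}(\cg^*)$, together with an isomorphism of algebras
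$$A_0:=H^\bullet\Phi(\cA_0)\cong\CC[\check G\times\Sigma].$$
Here $\check G\times\Sigma$ maps to $\cg^*$ by saturating the Kostant slice.

Let $J\to\Sigma$ be the centralizer of the Kostant slice, a smooth commutative group scheme. For an $R^W$-algebra $R'$ and an $R^W$-module $B$, write $B_{R'}=B\otimes_{R^W}R'$. The $\check G$-equivariant automorphisms of $A_{0,R'}$ over $\CC[\cg^*]_{R'}$ form the group $J(R')$.

There is a $W$-equivariant homomorphism $J\times_\Sigma\ft\to\check T\times\ft$, which is an isomorphism away from the root hyperplanes. Suppose that $R'$ is a discrete valuation ring, unramified over the generic point $\fp$ of the hyperplane attached to a root $\alpha$ of $\check G$. Then this homomorphism gives
\begin{equation}\label{eq:J}
J(R')=\{t\in\check T(R')\mid\alpha(t)\equiv1\bmod\fp\}.
\end{equation}
See \cite{BFM} and \cite[\S2.4]{Ngo}.

In particular, $A_{0,F}$ is graded by $\Lambda$. This grading is the decomposition by the fixed points $t^\lambda\in\Gr_G$ given by the localization theorem; see \cite{BF,YZ} and \cite[\S2.1.4]{BFT2}. (An overall sign $\lambda\mapsto-\lambda$ plays no role below.) On the metaplectic factor this statement involves a choice. The two gradings are $W$-equivariant, so on that factor they agree up to sign. Composing $\Phi$ with the automorphism $-1$ of $\mathfrak{sp}_{2n}^*$ changes the sign, and we normalize $\Phi$ so that the gradings agree.

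\section{Relevant orbits and a generation result}\label{sec:generation}
Regard $y\in M_\cK/M_\cO$ as an $\cO$-linear map $V'_\cO\to V_\cK/V_\cO$. Its image is isomorphic to $\bigoplus_{i=1}^k\cO/t^{\lambda_i}$ for a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_k>0)$, which we call the \emph{type} of $y$. Order partitions by comparing all their partial sums. The set of points of type $\leq\lambda$ is closed, because it is defined by bounds on the poles of minors.

\begin{lemma}\label{lem:orbits}
A relevant point of type $\lambda$ is $G_\cO$-conjugate to $y=\sum_{i=1}^kt^{-\lambda_i}f_i\otimes e_i$, where the $f_i\in V'$ and the $e_i\in V$ are bases of isotropic subspaces. If such points exist, they form one orbit, or two orbits of equal dimension when $N=2k$. Their stabilizers are connected.
\end{lemma}
\begin{proof}
Let $m$ lift a relevant point. The functional $\xi\mapsto\operatorname{Res}\langle m,\xi m\rangle$ on $\mathfrak g_\cO$ factors through $\xi\mapsto\xi m\in M_\cK/M_\cO$. It therefore equals $-2\operatorname{Res}\langle m',\xi m\rangle$ for some $m'\in M_\cO$. Replacing $m$ by $m+m'$, we may assume that $\langle m,\xi m\rangle\in\cO$ for all $\xi\in\mathfrak g$.

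Put $m$ in Smith normal form, $m=\sum_it^{-\lambda_i}f_i\otimes e_i$. Here the $f_i$ and the $e_i$ are parts of bases of $V'_\cO$ and $V_\cO$, and $\lambda_i\leq0$ for $i>k$. The condition for $\xi\in\mathfrak{sp}(V)$ gives $(f_i,f_j)\in t^{\lambda_i+\lambda_j}\cO$. If $H=\SO(V')$, the condition for $\xi\in\mathfrak h$ gives $\langle e_i,e_j\rangle\in t^{\lambda_i+\lambda_j}\cO$.

In the exceptional cases $H$ is transitive on each set $\{v\neq0\mid(v,v)=c\}$, so $\mathfrak hv=v^\perp$ for every $v\neq0$. If $k=2$, then $\langle e_1,e_2\rangle$ is a unit, and the condition for $\mathfrak h$ gives $(\mathfrak hf_1,f_2)=0$ modulo $t$. This contradicts the independence of $f_1,f_2$ modulo $t$. So $k\leq1$ in these cases.

Now take $i,j\leq k$, and choose $e_j^*\in V_\cO$ with $\langle e_i,e_j^*\rangle=\delta_{ij}$. Replace $e_i$ by $e_i+\frac12\sum_j\langle e_i,e_j\rangle e_j^*$. This does not change $m$ modulo $M_\cO$, and the new Gram matrix is quadratic in the old one. Iterating, we obtain isotropic $e_1,\dots,e_k$ in the limit. The same procedure applies to the $f_i$.

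The group $G$ is transitive on pairs of isotropic $k$-frames, except that for $N=2k$ there are two orbits, exchanged by $\mathrm O(V')$. By Hensel's lemma the same holds over $\cO$. This proves the first two assertions.

For the last one, choose the $e_i$ and $f_i$ to be weight vectors. The kernel of $\mathrm{Stab}(y)\to G$ is pro-unipotent, so it suffices to show that the image $\Pi$ is connected. The point $y$ determines the flags $V_c=\mathrm{span}(e_i\mid\lambda_i\geq c)$ and $V'_c=\mathrm{span}(f_i\mid\lambda_i\geq c)$, and the tensors
$$\sum_{\lambda_i=c}f_i\otimes e_i\in V'_c/V'_{c+1}\otimes V_c/V_{c+1}.$$
The subgroup of $G$ preserving these data is $\Pi_0\ltimes\Pi_u$, with $\Pi_u$ unipotent. The group $\Pi_0$ is the product of $\Sp_{2n-2k}$ and a Levi subgroup of $H$. It is connected and fixes $y$. Hence $\Pi=\Pi_0\ltimes(\Pi\cap\Pi_u)$ is connected.
\end{proof}

\begin{proposition}\label{prop:generation}
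The objects $\cF*E_0$, for $\cF\in\Sat^c$, generate $\cC$ under shifts, cones and direct summands.
\end{proposition}
\begin{proof}
Let $\mathbb O_\lambda\neq\emptyset$ be the set of relevant points of type $\lambda$. Then $k\leq n$, so $\lambda$ is a dominant coweight of $\Sp(V)$. Let $\cG_\lambda$ be the action on $E_0$ of the costandard object of the orbit $\Gr^\lambda_{\Sp(V)}$. By Section \ref{sec:weyl}, $\cG_\lambda$ is a shift of $\pi_*\mathcal N$. Here $\mathcal N$ is an equivariant twisted connection of rank one on
$$\{(\Gamma,y)\mid\Gamma\in\Gr^\lambda_{\Sp(V)},\ \operatorname{im}y\subset(\Gamma+V_\cO)/V_\cO\},$$
and $\pi(\Gamma,y)=y$. In particular, $\cG_\lambda$ is supported on points of type $\leq\lambda$.

Let $y$ be as in Lemma \ref{lem:orbits}. Comparing lengths, we see that $\pi^{-1}(y)$ consists of the self-dual lattices $\Gamma$ with $\Gamma+V_\cO=\Gamma^+$, where $\Gamma^+=V_\cO+\sum_it^{-\lambda_i}\cO e_i$. Choose isotropic vectors $e_j^*\in V$ dual to the $e_i$. Such a lattice is generated by the dual lattice of $\Gamma^+$ together with vectors
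$$t^{-\lambda_i}\Big(e_i+\sum_jc_{ij}e_j^*\Big),\qquad c_{ij}\in t^{\lambda_i}\cO/t^{\lambda_i+\lambda_j}\cO .$$
Self-duality means that $c_{ij}=c_{ji}$ modulo $t^{\lambda_i+\lambda_j}$. So $\pi^{-1}(y)$ is a single orbit of the pro-unipotent group of symplectic transformations
$$e_i\mapsto e_i+\sum_jc_{ij}e_j^*,\qquad c_{ij}=c_{ji}\in t^{\max(\lambda_i,\lambda_j)}\cO .$$
This group fixes $y$, and it acts trivially on the twisting because $y$ is relevant. Thus $\pi^{-1}(y)$ is an affine space on which $\mathcal N$ is constant. By base change, the restriction of $\cG_\lambda$ to each orbit in $\mathbb O_\lambda$ is a shift of the rank one object.

The support of an object $\cG\in\cC$ lies in the closure of finitely many relevant orbits. Choose $\lambda$ maximal among their types. Then $j:\mathbb O_\lambda\hookrightarrow M_\cK/M_\cO$ is open in that closure, and the cone of $\cG\to j_*j^!\cG$ involves only the remaining types and smaller ones. Apply this first to $\cG_\lambda$. By induction on $\lambda$, the $*$-extension of the rank one object from each relevant orbit lies in the generated subcategory. The same triangles then show that every $\cG$ does.
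\end{proof}

\section{A deequivariantized endomorphism algebra}\label{sec:deeq}
\begin{proposition}\label{prop:BB}
$\Ind(\cC)$ is equivalent to the category of $\cA$-modules in $\Sat$, as a module category over $\Sat$. The object $E_0$ corresponds to $\cA$.
\end{proposition}
\begin{proof}
The functor $\cF\mapsto\cF*E_0$ preserves compact objects, so its right adjoint is continuous. This adjoint is $\Sat$-linear because $\Sat$ is rigid \cite[Chapter 1, \S9]{GaR}. It is conservative by Proposition \ref{prop:generation}. Now apply the Barr--Beck--Lurie theorem.
\end{proof}

Set
$$A=H^\bullet\Phi(\cA)=\bigoplus_{\rho}\rho\otimes\Ext^\bullet(\IC_\rho*E_0,E_0)=H^\bullet_{G_\cO}(\Gr_G,\cR\otimes^!\cA).$$
Here $\rho$ runs over the irreducible representations of $\check G$, and $\cR=\bigoplus_\rho\rho\otimes\mathbb D\IC_\rho$ is the regular ring object; cf.\ \cite[\S5]{BFN2}. The twistings of $\cR$ and $\cA$ cancel. The graded algebra $A$ carries a $\check G$-action, and the unit of $\cA$ induces a homomorphism $\CC[\cg^*]\to A$.

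\begin{lemma}\label{lem:free}
$A$ is a free $R^W$-module.
\end{lemma}
\begin{proof}
Transport parity vanishing from $\Gr_{G'}$. It shows that $\IC_\rho$ is an iterated extension of even shifts of standard objects $\Delta_\lambda$, with all $\lambda$ in one component of $\Gr_{G'}$. By (R1), $\Ext^\bullet(\Delta_\lambda,\cA)$ is a shift of the free module $H^\bullet_{G_\cO}(\Gr_G^\lambda)$. By \eqref{eq:parity}, it is an even shift of $\Ext^\bullet(\Delta_\lambda,\cA_0)$. The latter lives in degrees of the parity of $\dim\Gr_{G'}^\lambda$, which is constant on a component. So all connecting homomorphisms vanish, and $\Ext^\bullet(\IC_\rho,\cA)$ is an extension of free modules.
\end{proof}

\section{Rigidity in codimension one}\label{sec:rigidity}
In this section an \emph{algebra} is a commutative algebra $B$ with a rational $\check G$-action and an equivariant homomorphism $\CC[\cg^*]\to B$. No grading is imposed. Isomorphisms preserve these structures, and are linear over the base ring after an extension of scalars.

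For a height one prime $\fp\subset R$, let $\tR$ be the strict henselization of $R_\fp$, with fraction field $\tF$. We define a local model $A_0(\fp)$. If $\fp$ is generated by a matter weight $\chi$, then $J_{\tR}=\check T_{\tR}$, so $A_{0,\tR}$ is graded by $\Lambda$. In this case we put
$$A_0(\fp)=\bigoplus_{\lambda\in\Lambda}\chi^{\max(0,\chi(\lambda))}\,(A_{0,\tR})_\lambda .$$
Replacing $\chi$ by $-\chi$ gives an isomorphic algebra. For all other $\fp$ we put $A_0(\fp)=A_{0,\tR}$. An automorphism of $A_0(\fp)$ is an element of $\check T(\tF)$ that preserves this lattice. So in both cases the automorphism group is $J(\tR)\subset\check T(\tR)$.

\begin{definition}
An algebra $B$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] it is torsion free over $R^W$, and is the intersection of its localizations at the height one primes of $R^W$;
\item[(A2)] $B_{R[1/g]}\cong A_{0,R[1/g]}$ for some non-zero $g\in R$;
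\item[(A3)] $B_{\tR}\cong A_0(\fp)$ for every height one prime $\fp\subset R$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:rigidity}
Any two admissible algebras are isomorphic. The automorphism group of an admissible algebra is the center $Z(\check G)$.
\end{proposition}
\begin{proof}
Let $B,B'$ be admissible. By (A2), the isomorphisms $\phi:B_F\to B'_F$ form a non-empty torsor under $\check T(F)$, with a compatible action of $W$. For each $\fp$, choose an isomorphism $\psi_\fp:B_{\tR}\to B'_{\tR}$ and write $\phi=t_\fp\psi_\fp$ with $t_\fp\in\check T(\tF)$. The valuation of $t_\fp$ is an element of $X_*(\check T)$. It does not depend on $\psi_\fp$, and by (A2) it vanishes for almost all $\fp$.

Since $R$ is factorial, we can choose $\phi$ so that all these valuations vanish. The set of such $\phi$ is $W$-stable and is a torsor under $\check T(R)=\check T(\CC)$. Such a $\phi$ restricts to an isomorphism over $\tR$ unless $\fp$ is a root hyperplane.

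Let $\alpha$ be a simple root of $\check G$, with coroot $\alpha^\vee$, reflection $s$ and hyperplane $\fp$. Then $s\phi=c_\alpha\phi$ for some $c_\alpha\in\check T(\CC)$. The reflection $s$ acts on $\tR$, trivially on the residue field. Hence $s\psi_\fp\equiv\psi_\fp$ modulo $\fp$. So $s\psi_\fp=j\psi_\fp$, where $j\in J(\tR)$ reduces to the identity. Let $\bar t$ be the reduction of $t_\fp$. Reducing the equality $c_\alpha=s(t_\fp)\,j\,t_\fp^{-1}$ gives
$$c_\alpha=s(\bar t)\,\bar t^{-1}=\alpha^\vee(\alpha(\bar t))^{-1}.$$
As $\alpha^\vee$ has finite kernel, $\alpha(\bar t)$ belongs to $\CC^\times$.

The simple roots are linearly independent. So we can multiply $\phi$ by an element of $\check T(\CC)$ to achieve $\alpha(\bar t)=1$ for all simple $\alpha$ at once. Then every $c_\alpha$ is $1$, and $\phi$ is $W$-invariant. By \eqref{eq:J}, $\phi$ is also an isomorphism over $\tR$ at the simple root hyperplanes. By $W$-invariance, the same holds at all root hyperplanes.

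Thus $\phi$ descends to $F^W$. By faithful flatness, it identifies the localizations of $B$ and $B'$ at every height one prime of $R^W$. By (A1), it identifies $B$ with $B'$.

Finally, an automorphism of $B$ gives an element of $\check T(F)$ that lies in $J(\tR)$ for all $\fp$. Such an element is constant, and by \eqref{eq:J} it is killed by all roots.
\end{proof}

\section{Invariant theory}\label{sec:invariants}
We show that $\CC[\check M]$ is admissible. Note that $\check M=\check G\times^QS$, where $Q$ is embedded diagonally in $\check G_1\times Q$.

\subsection{The categorical quotient}
As a graded $Q$-variety,
\begin{equation}\label{eq:S}
S\cong\fq\oplus U\oplus\CC^r,\quad\text{with $\GG_m$-weights }2;\ b;\ 4,8,\dots,4r .
\end{equation}
In the orthosymplectic rows $(b,r)=(a+1,\lfloor a/2\rfloor)$. For $\mathfrak f(4)$ we have $(b,r)=(6,1)$, and for $\mathfrak g(3)$ we have $(b,r)=(5,1)$. This is read off from the following decompositions under $\mathfrak{sl}_2\times Q$:
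\begin{gather*}
\cg_1=\mathfrak{so}_a\oplus(\CC^a\otimes U)\oplus\fq\quad\text{or}\quad\mathfrak{sp}_a\oplus(\CC^a\otimes U)\oplus\fq,\\
\mathfrak{sp}_6=\mathfrak{sl}_2\oplus(\CC^5\otimes U)\oplus\fq,\qquad\mathfrak g_2=\mathfrak{sl}_2\oplus(\CC^4\otimes U)\oplus\fq .
\end{gather*}
For $a=0$, formula \eqref{eq:S} is the definition of $S$.

For $N>1$, let $\chi:\GG_m\to Q$ be the cocharacter with weights $1,-1,0,\dots,0$ on $U$. As a cocharacter of $\check G$, it is conjugate to a matter weight. Indeed, it is $\beta+y_1$, where $\beta$ is a non-zero weight of the vector representation in the orthosymplectic rows. For $\mathfrak f(4)$ it is $\beta+y_1$ with $\beta=(\frac12,\frac12,\frac12)$. For $\mathfrak g(3)$, $\beta$ is the coroot of a long root of $\check G_1$, that is, a short root of $H$.

Let $d=\dim U$. The invariants of $Q$ on pairs $(x,v)\in\fq\oplus U$ form a polynomial ring in $d$ variables \cite{Sch}. Its generators are:
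\begin{itemize}
\item the generators of $\CC[\fq]^Q$;
\item the functions $(v,x^jv)$ for $0\leq j<2\lfloor d/2\rfloor$, with $j$ even if $U$ is orthogonal and $j$ odd if $U$ is symplectic;
\item the Pfaffian $x^{\wedge(d-1)/2}\wedge v$, if $d$ is odd.
\end{itemize}
For general $(x,v)$ the vector $v$ is cyclic for $x$. On this open set the stabilizers are trivial. The orbits in it are closed, since it is the non-vanishing locus of the invariant $\det(v,xv,\dots,x^{d-1}v)$.

\begin{lemma}\label{lem:quotient}
The moment map induces an isomorphism $\check M\git\check G=S\git Q\to\Sigma$.
\end{lemma}
\begin{proof}
The moment map is a submersion at points with trivial stabilizer. Hence $\CC[\Sigma]\to\CC[S]^Q$ is injective. It suffices to check that these graded polynomial rings have generators of the same degrees. We omit the generators of $\CC[\fq]^Q$, which occur on both sides. By \eqref{eq:S}, the remaining degrees for $\CC[S]^Q$ are, row by row,
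$$\{4,8,\dots,4n\},\quad\{4,8,\dots,4m-4;\,2m\},\quad\{4,8,\dots,4\max(m,n)\},\quad\{4,8,12\},\quad\{4,12\}.$$
These are twice the degrees of the basic invariants of $\check G_1$.
\end{proof}

\subsection{The non-free locus}
Let $\Sigma^{\mathrm{nf}}\subset\Sigma$ be the closed set of points over which the closed orbit has a non-trivial stabilizer. By Luna's slice theorem \cite{Lu1}, $\check M\to\Sigma$ is a $\check G$-torsor over its complement. For $N=1$ this set is empty.

\begin{lemma}\label{lem:nonfree}
Let $N>1$. Then $\Sigma^{\mathrm{nf}}$ has exactly one component of codimension one, namely the closure $D$ of the image of $S^\chi$. A general point of $S^\chi$ has a closed orbit and stabilizer $\chi(\GG_m)$. The non-zero weights of its slice representation are $1$ and $-1$, each occurring once. Moreover, $D$ is the image of the hyperplane $\{\chi=0\}\subset\ft$.
\end{lemma}
\begin{proof}
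The stabilizer of a closed orbit is reductive. If it is non-trivial, it contains a semisimple element $g\neq1$. Write $U=U'\oplus U''$, where $U'=U^g$ and $U''$ is the sum of the other eigenspaces. Since $\det g=1$, we have $\dim U''=2k\geq2$. The element $x$ preserves both summands, and $v\in U'$. Let $Q',Q''$ be the special orthogonal or symplectic groups of $U',U''$. The space of all such points has a quotient of dimension $(d-2k)+k+r=\dim\Sigma-k$ by $Q'\times Q''$. All decompositions with a given $k$ are conjugate. So only $k=1$ can give a divisor, and that divisor is $D$.

For $k=1$ we have $S^\chi=\fq'\oplus U'\oplus\CC\oplus\CC^r$ and $Z_Q(\chi)=Q'\times\GG_m$. By Luna's criterion \cite{Lu2}, the map $S^\chi\git Z_Q(\chi)\to S\git Q$ is finite, and closed $Z_Q(\chi)$-orbits in $S^\chi$ give closed $Q$-orbits. Hence $D$ is a divisor. At a general point of $S^\chi$, the vector $v$ is cyclic in $U'$ and $x|_{U''}$ is regular semisimple. So the orbit is closed and the stabilizer is $\chi(\GG_m)$. By \eqref{eq:S}, the slice representation is the sum of $U$ and a trivial representation.

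For $s\in S^\chi$, the element $\mu(1,s)$ is fixed by $\chi$. The formula for $\mu$ shows that it vanishes on the Lie algebra of $\chi(\GG_m)$. Its semisimple part is therefore conjugate under $Z_{\check G}(\chi)$ to a point of $\{\chi=0\}\subset\ft$. The last assertion follows by comparing dimensions.
\end{proof}

\begin{proposition}\label{prop:spectral}
The algebra $\CC[\check M]$ is admissible.
\end{proposition}
\begin{proof}
Since $\check M$ is smooth, (A1) holds if no prime divisor maps into a subset of codimension two in $\Sigma$. Such a divisor would be invariant, so it would come from a $Q$-stable prime divisor in $S$. If $Q$ has no characters, that divisor is the zero set of an invariant function, and its image is a divisor. If $Q=\SO_2$, the quotient map of $S$ is flat. This proves (A1).

Let $\ft_{\mathrm{reg}}$ be the complement of the root hyperplanes, and let $Z=\mu^{-1}(\ft_{\mathrm{reg}})$. Then $\check M\times_\Sigma\ft_{\mathrm{reg}}=\check G\times^{\check T}Z$. So $Z$ is a smooth affine $\check T$-variety with quotient $\ft_{\mathrm{reg}}$. Over a dense open set it is a $\check T$-torsor, which is Zariski locally trivial. This gives (A2).

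Suppose that $\fp$ is not generated by a matter weight. By Lemma \ref{lem:nonfree}, it lies over $\Sigma\setminus\Sigma^{\mathrm{nf}}$, where $\check M\to\Sigma$ is a $\check G$-torsor. That map is smooth there and factors through $\cg^*$. By Kostant's criterion, $\mu$ takes regular values there. So the preimage of the Kostant slice is a $J$-torsor. It is trivial over $\tR$, which gives $\CC[\check M]_{\tR}\cong A_{0,\tR}$.

In the remaining case we may assume, by $W$-symmetry, that $\fp=(\chi)$. A general point of $\{\chi=0\}$ is regular. The proof of Lemma \ref{lem:nonfree} shows that the closed $\check T$-orbit in $Z$ above it has stabilizer $\chi(\GG_m)$, with non-zero slice weights $\pm1$. Let $u,u'$ be the corresponding coordinates on the slice. Then $uu'$ is a local coordinate on the quotient, and its zero set is the non-free locus. So $uu'$ is a unit multiple of $\chi$, and we may rescale $u$ to make $uu'=\chi$. Choose a splitting $\check T=\chi(\GG_m)\times T'$. The slice theorem gives
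$$\CC[Z]\otimes_R\tR\cong\tR[u,u']/(uu'-\chi)\otimes\CC[T']\cong\bigoplus_{\lambda\in\Lambda}\chi^{\max(0,\chi(\lambda))}\tR\,e^\lambda .$$
Inducing from $\check T$ to $\check G$, we obtain $A_0(\fp)$.
\end{proof}

\section{Localization}\label{sec:localization}
We first recall the ring object version of the abelianization map of \cite[\S5]{BFN1}.

\begin{lemma}\label{lem:levi}
Let $\mathcal B$ be an untwisted ring object on $\Gr_G$. Let $L\supset T$ be a Levi subgroup, and let $i:\Gr_L\to\Gr_G$ be the embedding. Then
$$i_*:H^\bullet_{L_\cO}(\Gr_L,i^!\mathcal B)\otimes_{R^{W_L}}R\to H^\bullet_{G_\cO}(\Gr_G,\mathcal B)\otimes_{R^W}R$$
is a homomorphism of algebras. It becomes an isomorphism after inverting the roots that are not roots of $L$.
\end{lemma}
\begin{proof}
Call the two cohomology rings $B_L$ and $B_G$. Convolution makes
$$B'=H^\bullet_{L_\cO}(\Gr_G,\mathcal B)=R^{W_L}\otimes_{R^W}B_G$$
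a $(B_L,B_G)$-bimodule, and $i_*(x)=x\cdot1$. In the absence of loop rotation, $R^{W_L}$ is central in $B_L$ and $R^W$ is central in $B_G$. So $B_L$ acts on the algebra $B'$ by endomorphisms of right $B'$-modules. Hence $i_*$ is multiplicative. The identity component of the $T$-stabilizer of a point outside $\Gr_L$ is killed by a root outside $L$. So the second assertion is the localization theorem.
\end{proof}

\begin{proposition}\label{prop:geometric}
The algebra $A$ is commutative and admissible.
\end{proposition}
\begin{proof}
Condition (A1) follows from Lemma \ref{lem:free}. Fix a height one prime $\fp\subset R$. Let $L\supset T$ be the Levi subgroup whose roots are those lying in $\fp$. Let $M'$ be the sum of the weight spaces of $M_0$ whose weights lie in $\fp$. There are decompositions of $L$-modules
$$M=M'\oplus T^*Y,\qquad M_0=M'\oplus T^*Y_0 .$$
For $L=T$ this is clear. If $\fp$ is a root hyperplane, it contains no matter weight. The weights outside $M'$ are then non-trivial on the connected center of $L$, and a general central cocharacter provides $Y$ and $Y_0$.

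No weight of $Y_0$ lies in $\fp$. The same holds for $Y$, unless $\fp=(\chi)$ for a matter weight $\chi$. In that case $L=T$ and exactly one weight of $Y$ lies in $\fp$; we take it to be $-\chi$.

Put $\cG=i^!\cR\otimes^!\cA_{L,M'}$. For a ring object $\cE$, let $h(\cE)$ be the localization at $\fp$ of $H^\bullet_T(\Gr_L,\cG\otimes^!\cE)$. Lemma \ref{lem:levi} and properties (R1)--(R3) give homomorphisms of algebras
$$A_{R_\fp}\cong h(\cA_{L,T^*Y})\xrightarrow{\ z\ }h(\cE_Y),\qquad A_{0,R_\fp}\cong h(\cA_{L,T^*Y_0})\xrightarrow{\ z_0\ }h(\cE_{Y_0}).$$
They respect the $\check G$-action and the map from $\CC[\cg^*]$, since both come from the factor $\cR$ and the unit.

On each $L_\cO$-orbit, $z$ and $z_0$ are multiplication by equivariant classes whose restrictions to the fixed points are given by (R3). Such a class becomes invertible at $\fp$ if none of its factors lies in $\fp$. Filtering by orbits, we see that $z_0$ is an isomorphism. So is $z$, unless $\fp=(\chi)$. In that case $z$ is multiplication by a unit times $\chi^{\max(0,\chi(\lambda))}$ on the summand of $t^\lambda$.

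We now compare the two targets. The invertible ring objects $\cE_Y$ and $\cE_{Y_0}$ have the same twisting, and the components of $\Gr_L$ are simply connected. So they are isomorphic on each component up to a shift, which is even by \eqref{eq:parity}. Their multiplications differ by a $2$-cocycle $c_\fp$ on $\pi_0(\Gr_L)=\pi_1(L)$ with values in $\CC^\times$. This proves (A3), except that the multiplication of $A_0(\fp)$ is twisted by $c_\fp$.

It remains to remove this twist. Let $b_\fp(\lambda,\nu)=c_\fp(\lambda,\nu)/c_\fp(\nu,\lambda)$, viewed as an alternating bimultiplicative form on $\Lambda$. After tensoring with $F$, all the maps above respect the decomposition by fixed points. Since $A_0$ is commutative, we get
$$xx'=b_\fp(\lambda,\nu)\,x'x\qquad\text{for }x\in(A_F)_\lambda,\ x'\in(A_F)_\nu .$$
The ring $A_{0,F}$ is a domain, and all its graded pieces are non-zero. Hence $b_\fp$ does not depend on $\fp$. Taking for $\fp$ each root hyperplane in turn, we find that this form kills every coroot of $G$. It therefore descends to $\pi_1(G)$. This group is cyclic, so the form is trivial.

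Thus $A\subset A_F$ is commutative and each $c_\fp$ is symmetric. A symmetric cocycle with values in the divisible group $\CC^\times$ is a coboundary. Rescaling the components of $\Gr_L$ removes it, and (A3) follows. The same argument with $L=T$, after inverting all roots and all weights of $M$, proves (A2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Propositions \ref{prop:rigidity}, \ref{prop:spectral} and \ref{prop:geometric} give an equivariant isomorphism $A\cong\CC[\check M]$ over $\CC[\cg^*]$. Both gradings commute with $\check G$ and give $\cg$ degree $2$. By Proposition \ref{prop:rigidity}, they differ by a cocharacter of $Z(\check G)$. This center is finite unless $N=2$, in which case it is $Q=\SO_2$.

For $N=2$, consider the $\check G_1$-invariants of $Q$-weight $\pm1$. In $A$ they start in degree $2n$, by (R1). In $\CC[\check M]$ they start in degree $b=2n$, by \eqref{eq:S}. So the cocharacter is trivial in this case too.
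\end{proof}

\section{Formality}\label{sec:formality}
We use weights, as in \cite{BF}. The D-modules in $\cC$ can be irregular, so we let the Galois group act on the ring object $\cA$ instead.

\begin{proposition}\label{prop:formality}
There is a monoidal equivalence $\Sat\cong\mathrm{QCoh}^{[]}_{\check G}(\cg^*)$ that agrees with $\Phi$ on the objects $\IC_\rho$ and their Ext groups, and sends the algebra $\cA$ to $A$ with zero differential.
\end{proposition}
\begin{proof}
\emph{Step 1: a symmetry of $\cA$.} Objects of $\Sat^c$ are regular holonomic. Under the Riemann--Hilbert correspondence they are constructible complexes on the $\mu_2$-gerbe of square roots of the determinant bundle. Fix an isomorphism $\CC\cong\overline{\mathbb Q}_\ell$ of coefficient fields. The comparison theorem identifies $\Sat^c$ with the corresponding $\ell$-adic category over $\overline{\mathbb Q}$. The same holds for $\Sp(M)$, compatibly with convolution and with the lax monoidal pullback along $\Gr_G\to\Gr_{\Sp(M)}$.

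All these geometric data are defined over a number field. Choose an element $\sigma$ of its absolute Galois group whose cyclotomic character has infinite order. It acts on both categories by monoidal autoequivalences, which fix each $\IC_\lambda$ up to isomorphism and commute with the pullback. It acts on $H^{2i}_G(\mathrm{pt})$ by $q^i$, where $q$ is not a root of unity. By Lemma \ref{lem:omega}, $\sigma$ fixes the universal ring objects. By (R1) and (R2), we may therefore choose isomorphisms of algebras $\sigma\cA\cong\cA$ and $\sigma\cA_0\cong\cA_0$.

\emph{Step 2: purity.} On the heart $\Rep(\check G)$ of $\Sat^c$, the functor $\sigma$ commutes with the monoidal fibre functor
$$\rho\mapsto\Ext^\bullet(\IC_\rho,\cA_0)\otimes_{R^W}\CC=\rho^* .$$
So it is induced by an automorphism of $\check G$. This automorphism fixes all irreducible representations, and hence is inner. Choose a monoidal trivialization of $\sigma$ on the heart.

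Now $\sigma$ acts by $\check G$-equivariant graded automorphisms on $\Sym(\cg[-2])$ and on $A$. It acts by a scalar on each simple or central summand of $\cg$. Looking at quadratic invariants, we see that this scalar is $\pm q$. Replacing $\sigma$ and $q$ by their squares, we may assume that it is $q$.

Choose $c$ with $c^2=q$. Then $\sigma\circ c^{-\deg}$ is an automorphism of the admissible algebra $A$. By Proposition \ref{prop:rigidity}, it is given by an element of $Z(\check G)$. Absorb this element into the trivialization on the heart; this does not affect the action on $\cg$. Now $\sigma$ acts as $c^i$ on all the groups $\Ext^i(\IC_\rho,\IC_{\rho'})$ and $\Ext^i(\IC_\rho,\cA)$.

\emph{Step 3: purity implies formality.} We use a standard argument; cf.\ \cite{CH}. Let $\mathsf P$ be the symmetric monoidal $\infty$-category of complexes with an automorphism acting on $H^i$ as $c^i$. For $X,X'\in\mathsf P$, the automorphism acts on $H^i\Hom(X,X')$ as $c^i$, which equals $1$ only for $i=0$. So the complex of equivariant maps has no negative cohomology, and its $H^0$ is the space of graded maps $H^\bullet X\to H^\bullet X'$. Thus $\mathsf P$ is the ordinary category of graded vector spaces. The forgetful functor from $\mathsf P$ to complexes is therefore isomorphic to $H^\bullet$ as a symmetric monoidal functor.

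Let $\mathcal I\subset\Sat^c$ be the full monoidal subcategory of the objects $\IC_\rho$. Then $\Sat$ is the category of right $\mathcal I$-modules with Day convolution. The algebra $\cA$ is the lax monoidal module $\Hom(-,\cA)$. By Steps 1 and 2, both $\mathcal I$ and this lax monoidal module are enriched over $\mathsf P$. So they are simultaneously equivalent to their cohomology. By derived Satake, $H^\bullet\mathcal I$ is the monoidal category of the modules $\rho\otimes\Sym(\cg[-2])$. The lax monoidal module $\Ext^\bullet(-,\cA)$ is the algebra $A$.
\end{proof}

This is the dg-enhancement of derived Satake used in Theorem \ref{thm:main}. The construction is functorial for $\sigma$-equivariant functors. In particular, it identifies the functor $\Sat_{G_i}\to\Sat$ from each factor with pullback along the corresponding projection of $\cg^*/\check G$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:end}
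By Proposition \ref{prop:BB}, $\Ind(\cC)$ is the category of $\cA$-modules in $\Sat$. By Proposition \ref{prop:formality} and Theorem \ref{thm:dual}, this is the category of $\CC[\check M]$-modules in $\mathrm{QCoh}^{[]}_{\check G}(\cg^*)$, that is, $\mathrm{QCoh}^{[]}_{\check G}(\check M)$. These are equivalences of module categories over $\Sat$, and they send $E_0$ to the structure sheaf. The category $\cC$ is idempotent complete, so passing to compact objects gives the theorem. \qed

\begin{thebibliography}{BDFRT}
\bibitem[BDFRT]{BDFRT} A. Braverman, G. Dhillon, M. Finkelberg, S. Raskin, R. Travkin, \emph{Coulomb branches of noncotangent type}, arXiv:2201.09475.
\bibitem[BF]{BF} R. Bezrukavnikov, M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[BFKT]{BFKT} A. Braverman, M. Finkelberg, D. Kazhdan, R. Travkin, \emph{Relative Langlands duality for $\osp(2n+1|2n)$}, arXiv:2412.20544.
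\bibitem[BFM]{BFM} R. Bezrukavnikov, M. Finkelberg, I. Mirkovi\'c, \emph{Equivariant homology and K-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).
\bibitem[BFN1]{BFN1} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[BFN2]{BFN2} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Ring objects in the equivariant derived Satake category arising from Coulomb branches}, arXiv:1706.02112.
\bibitem[BFT1]{BFT1} A. Braverman, M. Finkelberg, R. Travkin, \emph{Orthosymplectic Satake equivalence}, arXiv:1912.01930.
\bibitem[BFT2]{BFT2} A. Braverman, M. Finkelberg, R. Travkin, \emph{Orthosymplectic Satake equivalence, II}, arXiv:2207.03115.
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
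\bibitem[CH]{CH} J. Cirici, G. Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Di]{Di} B. da Silveira Dias, \emph{Rankin--Selberg duality via gluing}, arXiv:2607.22965.
\bibitem[DLYZ]{DLYZ} G. Dhillon, Y. W. Li, Z. Yun, X. Zhu, \emph{Endoscopy for metaplectic affine Hecke categories}, arXiv:2507.16667.
\bibitem[FU]{FU} M. Finkelberg, I. Ukraintsev, \emph{Hyperspherical equivariant slices and basic classical Lie superalgebras}, arXiv:2211.16007.
\bibitem[Fu]{Fu} H. Fu, \emph{Derived Weil representation and relative Langlands duality}, arXiv:2603.26058.
\bibitem[GaR]{GaR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry}, Vol. I, AMS, 2017.
\bibitem[Gi]{Gi} V. Ginzburg, \emph{Pointwise purity, derived Satake, and symplectic duality}, arXiv:2508.15958.
\bibitem[GW]{GW} T. Gannon, B. Webster, \emph{Functoriality of Coulomb branches}, arXiv:2501.09962.
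\bibitem[Lu1]{Lu1} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[Lu2]{Lu2} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
\bibitem[Lys]{Lys} S. Lysenko, \emph{Geometric theta-lifting for the dual pair $\SO_{2m},\Sp_{2n}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Mez]{Mez} D. Mezer, \emph{Towards the relative Langlands duality for orthosymplectic pairs}, arXiv:2606.03187.
\bibitem[Ng\^o]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Sch]{Sch} G. Schwarz, \emph{Representations of simple Lie groups with regular rings of invariants}, Invent. Math. 49 (1978).
\bibitem[Te]{Te} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).
\bibitem[YZ]{YZ} Z. Yun, X. Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory 15 (2011).
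\end{thebibliography}
\end{document}
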